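\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheorem*{MainAgain}{Theorem \ref{thm_main}}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SFH}{SFH}
\DeclareMathOperator{\Khr}{Khr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\im}{im}
\newcommand{\HF}{\widehat{\mathrm{HF}}}
\newcommand{\CFA}{\widehat{\mathrm{CFA}}}
\newcommand{\CFD}{\widehat{\mathrm{CFD}}}
\newcommand{\DD}{\mathrm{DD}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}

\title{Essential tori and the rank of Heegaard Floer homology}
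\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rank of the Heegaard Floer homology of an irreducible rational homology sphere bounds the number of its disjoint, non-parallel incompressible tori, and that $n$ nested tori force rank at least $2^n$. Khovanov homology bounds essential Conway spheres in the same way.
\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer homology \cite{OS04} associates to a closed oriented $3$-manifold $Y$ a finite-dimensional vector space $\HF(Y)$ over $\bF=\bZ/2$. Its dimension is sensitive to incompressible tori. Hedden and Levine \cite{HL} showed that a splice of two nontrivial knots in $S^3$ is never an L-space. Eftekhary \cite{Eft} and Hanselman--Rasmussen--Watson \cite{HRW} extended this to all toroidal integer homology spheres, and the latter authors proved that $\dim\HF(Y)\ge5$ whenever $Y$ contains a separating essential torus. For knots, rank inequalities across a satellite torus were obtained by Shen \cite{Shen} and by Baldwin--Hanselman--Sivek \cite{BHS}.

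The bound $5$ does not improve when $Y$ contains more tori, and we know of no earlier bound for closed manifolds that does.

\begin{Question}
Does $\dim\HF(Y)$ bound the number of tori in the JSJ decomposition of $Y$?
\end{Question}

We give a positive answer for rational homology spheres. A \emph{torus system} in $Y$ is a nonempty collection of disjoint, pairwise non-parallel, incompressible tori. Cutting $Y$ along the system produces its \emph{blocks}. A block is \emph{outer} if its boundary is connected, and \emph{inner} otherwise. The system is \emph{nested} if no block has more than two boundary components.

\begin{Theorem}\label{thm_main}
Let $Y$ be an irreducible rational homology sphere. Suppose $Y$ has a torus system with $n$ tori and $k$ inner blocks. Then
$$
\dim_\bF\HF(Y)\ge\max\{2^{k+1},\,2n-2\}.
$$
If the system is nested, then $\dim_\bF\HF(Y)\ge 2^n$. If $Y$ is a graph manifold, then $\dim_\bF\HF(Y)\ge2^{(n+1)/2}$.
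\end{Theorem}

For example, an irreducible L-space $Y$ contains at most $\log_2|H_1(Y;\bZ)|$ nested tori. Exponential growth is the correct order in the nested case: by the pairing theorem of \cite{LOT18}, stacking copies of one inner block with a fixed gluing map increases the rank at most exponentially. Passing to double branched covers gives the following.

\begin{Corollary}\label{cor_Kh}
Let $L\subset S^3$ be a prime non-split link with nonzero determinant. Suppose $L$ has $n\ge1$ disjoint, pairwise non-parallel, essential Conway spheres. Then $\dim_\bF\Khr(L;\bF)\ge 2n-2$. If the spheres are nested, then $\dim_\bF\Khr(L;\bF)\ge2^n$.
\end{Corollary}

Li, Xie and Zhang \cite{LXZ} bound the Floer homology of a two-component link exterior by combining three tools: a factor of two that splits off with a pair of sutures, the Torres formula with the parities it forces, and the detection of the Thurston norm. Parts (2) and (3) of Proposition \ref{prop_omega} below adapt their use of the Torres formula. We bound the Floer homology of every inner block. With twisted coefficients, each boundary torus splits off a factor of two, and we show that what remains is supermultiplicative under gluing.

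To be precise, let $X$ be a compact connected oriented $3$-manifold bounded by $d\ge2$ tori. Define
\begin{equation}\label{eq_omega}
\omega(X)=2^{-d}\min_{\gamma,\,\xi}\ \dim\SFH(X,\gamma;\xi).
\end{equation}
Here $\gamma$ consists of two parallel essential sutures on each boundary torus, $\xi$ is a character of $H_2(X)$, and $\SFH(X,\gamma;\xi)$ is the twisted sutured Floer homology recalled in Section \ref{sec_sutured}. Theorem \ref{thm_main} rests on two propositions.

\begin{Proposition}\label{prop_product}
Let $Y$ be a closed irreducible oriented $3$-manifold with a torus system whose tori are all separating. Let $X_1,\dots,X_k$ be the inner blocks. Then
$$
\dim_\bF\HF(Y)\ge 2\,\omega(X_1)\cdots\omega(X_k).
$$
\end{Proposition}

\begin{Proposition}\label{prop_omega}
Suppose $X$ is irreducible and $\partial X$ consists of $d\ge2$ incompressible tori.
\begin{enumerate}
\item We have $\omega(X)\ge1$. If the Thurston norm of $X$ is not identically zero, then $\omega(X)\ge2$. If $X$ is hyperbolic, then $\omega(X)\ge d+1$.
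\item If $X$ is the exterior of a link $K\cup U$ in an integer homology sphere and $l=|\lk(K,U)|>0$, then $\omega(X)\ge l$.
\item Suppose in (2) that the ambient manifold is $S^3$, that $U$ is an unknot, and that no Seifert disk of $U$ meets $K$ transversely in exactly $l$ points. Then $\omega(X)\ge l+2$.
\end{enumerate}
\end{Proposition}

To prove Proposition \ref{prop_product}, we deform the bordered invariant of each outer block until it splits off a loop around the puncture of the torus. We then identify this loop with half of the invariant of a twisted sutured boundary. The deformation is an algebraic relative of the smoothing of immersed curves in \cite{HRW}, and Lemma \ref{lem_outer} plays the role of the peg wrapping used there.

Section \ref{sec_sutured} proves Proposition \ref{prop_omega}. Section \ref{sec_bordered} develops the bordered tools, and Section \ref{sec_product} proves Proposition \ref{prop_product}. Theorem \ref{thm_main} and Corollary \ref{cor_Kh} are deduced in Section \ref{sec_main}.

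\section{Twisted sutured Floer homology}\label{sec_sutured}

This section collects the facts we need about twisted coefficients and uses them to estimate $\omega$.

Let $\bK$ be an algebraic closure of $\bar\bF((s))$. Extend the $s$-adic valuation to $\bK$, and let $\cO$ be the valuation ring and $\fm$ its maximal ideal, so that $\cO/\fm=\bar\bF$.

Let $(X,\gamma)$ be a balanced sutured manifold \cite{Juh06} and let $\xi\colon H_2(X)\to\bK^*$ be a character. In an admissible Heegaard diagram, $H_2(X)$ is the group of periodic domains, which is a direct summand of the group of all domains. Hence we can give each region a weight in $\bK^*$ so that the resulting multiplicative weight on domains restricts to $\xi$. Counting holomorphic curves with these weights defines $\SFH(X,\gamma;\xi)$. This $\bK$-vector space has a relative $\bZ/2$-grading and a relative $H_1(X)$-grading.

Call $\xi$ \emph{generic} if its values on a basis of $H_2(X)$ are algebraically independent. The rank of a matrix cannot increase under specialization, so the minimum in \eqref{eq_omega} is attained at a generic character.

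From now on $\partial X$ is a union of tori $T_1,\dots,T_d$, and $\gamma$ consists of two parallel essential sutures on each $T_i$. Let $\mu_i\in H_1(X)$ be the class of one suture on $T_i$. We write $X^\circ$ for $X$ with an open ball removed and a single suture on the new boundary sphere $S$.

\begin{Proposition}[{\cite[Section 9]{Juh06}}]\label{prop_ball}
If $d=0$, then $\SFH(X^\circ)\cong\HF(X)$. If $d>0$ and $\xi$ is a character of $H_2(X^\circ)$ with $\xi(S)=1$, then $\xi$ descends to $H_2(X)$ and
$$\dim\SFH(X^\circ;\xi)=2\dim\SFH(X,\gamma;\xi).$$
\end{Proposition}

For $h\in H^1(X;\bZ)$, let $\|h\|$ denote the Thurston norm. The \emph{$h$-width} of a nonzero $H_1(X)$-graded vector space is the largest difference between two values of $h$ on its support.

\begin{Proposition}[\cite{Juh08,FJR}]\label{prop_norm}
Suppose $X$ is irreducible and $\partial X$ is nonempty and incompressible. Then $\SFH(X,\gamma;\xi)\ne0$ for every $\xi$, and its $h$-width is at least $\|h\|+\sum_i|h(\mu_i)|$.
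\end{Proposition}

\begin{remark}
The cited sources treat the trivial character. Proposition \ref{prop_ball} comes from a stabilization of the diagram, which adds a two-generator complex whose differential is a multiple of $1+\xi(S)$. Proposition \ref{prop_norm} is obtained by decomposing along a norm-minimizing surface and its reverse. It uses only Juh\'asz's decomposition theorem and the resulting non-vanishing for taut sutured manifolds. Both are proved with twisted coefficients in \cite[Section 2]{Wang} and \cite[Section 4.4]{AL}.
\end{remark}

The Euler characteristic does not depend on $\xi$. We write $\doteq$ for equality up to a unit.

\begin{Proposition}[\cite{FJR,Torres,Turaev}]\label{prop_euler}
Let $X$ be the exterior of a link $L=K\cup U$ in an integer homology sphere, with $l=|\lk(K,U)|>0$. The graded Euler characteristic of $\SFH(X,\gamma;\xi)$ is $(1-\mu_1)(1-\mu_2)\Delta_L$ up to a unit. If $x,y$ are the variables of $K,U$, then
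$$\Delta_L(1,y)\doteq(1+y+\cdots+y^{l-1})\,\Delta_U(y).$$
\end{Proposition}

The next lemma supplies the factors of two. The operators in its proof are the basepoint actions studied in \cite{Sarkar,BLS,Zemke}, and their Clifford relations appear in \cite{BLS}.

\begin{Lemma}\label{lem_clifford}
Suppose $d\ge2$ and $\xi(T_i)\neq1$ for all $i$. Then there is a graded vector space $W$ such that
$$\SFH(X,\gamma;\xi)\cong W\otimes V_1\otimes\cdots\otimes V_d,$$
where $V_i$ has two generators of opposite parity whose $H_1(X)$-gradings differ by $\mu_i$.
\end{Lemma}

\begin{proof}
Fill each $T_i$ along its sutures, and take an admissible diagram for the link of cores, with basepoints $w_i,z_i$ on the $i$-th component. These two points lie in one component $A_i$ of the complement of the $\alpha$-curves, and in one component $B_i$ of the complement of the $\beta$-curves. The periodic domain $A_i-B_i$ represents $\pm[T_i]$. Therefore the sum $c_i$ of the weights of $A_i$ and $B_i$ is nonzero.

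Let $\Phi_i$ be the weighted count of index one disks that cross $w_i$ once and miss all other basepoints. Define $\Psi_i$ in the same way using $z_i$. Consider the ends of the index two moduli spaces with total basepoint multiplicity at most two. Apart from broken disks, the only ends are the boundary degenerations with domain $A_i$ or $B_i$. Each of these is counted once modulo $2$ because $d\ge2$ \cite[Theorem 5.5]{OS08}. Thus $\Phi_i$ and $\Psi_i$ are chain maps, and on homology
$$\Phi_i^2=\Psi_i^2=0,\qquad \Phi_i\Psi_i+\Psi_i\Phi_i=c_i,$$
while operators with different indices commute.

These relations define a tensor product of $d$ algebras of $2\times2$ matrices. Hence the homology is the direct sum, over all $I\subset\{1,\dots,d\}$, of the isomorphic images of $W=\bigcap_i\ker\Phi_i$ under $\prod_{i\in I}\Psi_i$. Finally, $\Psi_i$ changes the parity and shifts the $H_1(X)$-grading by $\pm\mu_i$.
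\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_omega}]
Choose $\gamma$ and a generic $\xi$ that realize $\omega(X)$. Since $d\ge2$, each $[T_i]$ has infinite order in $H_2(X)$. So Lemma \ref{lem_clifford} applies and $\omega(X)=\dim W$. By Proposition \ref{prop_norm}, the space $W$ is nonzero, and its $h$-width is at least $\|h\|$ for every $h$.

(1) The first two claims are now immediate. If $X$ is hyperbolic, then $\|h\|>0$ for all $h\ne0$. The support of $W$ therefore affinely spans $H_1(X;\mathbb{Q})$, which has dimension at least $d$.

(2) Since $l>0$, the classes $\mu_i$ are nonzero in $H_1(X)\cong\bZ^2$. By Proposition \ref{prop_euler}, the graded Euler characteristic of $W$ is $\Delta_L$ up to a unit. Hence $\dim W\ge|\Delta_L(1,1)|=l$.

(3) Let $h$ be $1$ on the meridian of $U$ and $0$ on the meridian of $K$, and grade $W$ by $h$. Since $\Delta_U=1$, Proposition \ref{prop_euler} shows that $W$ has odd dimension in $l$ consecutive degrees and even dimension in all others. A norm-minimizing surface for $h$ can be chosen so that its boundary is one longitude of $U$ and $l$ meridians of $K$. These curves lie on a single component, which has positive genus by assumption. Thus $\|h\|>l-1$, and $W$ is nonzero in some degree of even dimension.
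\end{proof}

\section{Bordered Floer homology}\label{sec_bordered}

The goal of this section is Proposition \ref{prop_cap}, which computes the twisted invariant of $T^2\times[0,1]$ with one bordered and one sutured boundary component. We begin with some linear algebra over $\bar\bF$ or $\bK$.

Recall from \cite[Section 11.1]{LOT18} that the torus algebra is spanned by two idempotents and the elements $\rho_I$ with $I\in\{1,2,3,12,23,123\}$. The product $\rho_I\rho_J$ is $\rho_{IJ}$ if the concatenation $IJ$ is in this set, and is zero otherwise. A reduced type D structure is a finite-dimensional space $N=N_0\oplus N_1$ with structure map $\delta^1=\sum_I\rho_I\otimes D_I$. Every finite-dimensional type D structure is homotopy equivalent to a reduced one.

Put $N^0=N^2=N_0$ and $N^1=N^3=N_1$. Let $\widetilde N=N^0\oplus N^1\oplus N^2\oplus N^3$ carry the map whose component $N^i\to N^j$, for $i<j$, is $D_{i+1\cdots j}$. The type D relation says exactly that this map is a differential. We filter $\widetilde N$ by the subcomplexes $\bigoplus_{j\ge i}N^j$.

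Thus $N$ is determined by $\widetilde N$ and the two identifications
$$\varphi\colon N^2\to N^0,\qquad \psi\colon N^3\to N^1,$$
and any other pair of isomorphisms $(\varphi,\psi)$ also defines a type D structure. An isomorphism of type D structures is the same as a filtered chain isomorphism whose associated graded map commutes with $\varphi$ and $\psi$.

We call $N$ \emph{closed} if $\widetilde N$ is acyclic. In this case, after a filtered change of basis, $\widetilde N$ is a direct sum of six complexes $C_{ij}\xrightarrow{\ 1\ }C_{ij}$, one for each $i<j$, with source in $N^i$ and target in $N^j$. We order the summands of each $N^i$ as follows:
\begin{equation}\label{eq_levels}
\begin{aligned}
N^0&=C_{03}\oplus C_{02}\oplus C_{01}, &\quad N^1&=C_{01}\oplus C_{13}\oplus C_{12},\\
N^2&=C_{12}\oplus C_{02}\oplus C_{23}, & N^3&=C_{23}\oplus C_{13}\oplus C_{03}.
\end{aligned}
\end{equation}
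Comparing dimensions gives
\begin{equation}\label{eq_dims}
\dim C_{01}=\dim C_{23},\qquad\dim C_{12}=\dim C_{03}.
\end{equation}
Including a first summand, applying one of $\varphi^{\pm1},\psi^{\pm1}$, and projecting to a last summand defines four maps
\begin{equation}\label{eq_cycle}
C_{03}\xrightarrow{\varphi^{-1}}C_{23}\xrightarrow{\ \psi\ }C_{12}\xrightarrow{\ \varphi\ }C_{01}\xrightarrow{\psi^{-1}}C_{03}.
\end{equation}
Let $\Lambda_N$ be their composition. Equivalently, $\Lambda_N$ is $D_1D_2D_3$, restricted to $C_{03}\subset N^0$ and projected to $C_{03}\subset N^3$.

For an endomorphism $\Lambda$ of a vector space $E$, let $B(\Lambda)$ be the type D structure on four copies $a(E),b(E),c(E),d(E)$ of $E$ given by
$$
\delta^1a(v)=\rho_3\, b(v)+\rho_{123}\,d(v),\quad
\delta^1b(v)=\rho_2\,c(v),\quad
\delta^1c(v)=\rho_1\,d(\Lambda v).
$$
A scalar $\lambda$ is regarded as an endomorphism of a line. For invertible $\Lambda$, the immersed curve of $B(\Lambda)$ is a loop around the puncture.

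\begin{Lemma}\label{lem_split}
Let $N$ be closed, and let $\Lambda'$ be the restriction of $\Lambda_N$ to the sum of its generalized eigenspaces with nonzero eigenvalues. Then $N\cong B(\Lambda')\oplus N''$, where $N''$ is closed and $\Lambda_{N''}$ is nilpotent.
\end{Lemma}

\begin{proof}
Any linear map $f$ from one summand of $N^i$ in \eqref{eq_levels} to an earlier summand of $N^i$ extends to a filtered chain map of $\widetilde N$. Indeed, if $f$ goes from a source to a target, extend it by zero. If it goes between two sources or between two targets, use the same map at the other ends. The ordering ensures that this second map strictly raises the filtration. Hence we may compose $\varphi$ or $\psi$ with $1+f$ without changing $N$ up to isomorphism. This operation does not change the maps \eqref{eq_cycle}.

By Fitting's lemma, the four spaces in \eqref{eq_cycle} split as $C_{ij}'\oplus C_{ij}''$ compatibly with the four maps. The maps are isomorphisms on the spaces $C'_{ij}$, and their composition is nilpotent on $C''_{03}$.

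Using maps $C_{01}'\to C_{03}\oplus C_{02}$ in $N^0$, we arrange that $\varphi(C_{12}')=C_{01}'$. Using maps $C_{02}\oplus C_{23}\to C_{12}'$ in $N^2$, we arrange that the $C_{01}'$-component of $\varphi$ vanishes on $C_{02}\oplus C_{23}$. It already vanishes on $C_{12}''$. So $\varphi$ is the direct sum of an isomorphism $C_{12}'\to C_{01}'$ and an isomorphism between the remaining summands. The same two steps, applied to the inverse of the latter, split off $C_{03}'\to C_{23}'$. Treat $\psi$ in the same way.

The spaces $C'_{ij}$ now span a direct summand of $N$, and this summand is $B(\Lambda')$.
\end{proof}

For an endomorphism $\Theta$ of $E$, let $U(\Theta)$ be the bounded type A module on four copies $x_0(E),\dots,x_3(E)$ of $E$ with operations
$$
m_2(x_i(v),\rho_{i+1\cdots j})=x_j(v)\quad(i<j),\qquad
m_4(x_0(v),\rho_3,\rho_2,\rho_1)=x_3(\Theta v).
$$

\begin{Lemma}\label{lem_pair}
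Let $\theta$ and $\lambda$ be scalars.
\begin{enumerate}
\item For every reduced $N$ we have $U(0)\boxtimes N=\widetilde N$. If $N$ is closed, then
$$\dim H(U(\theta)\boxtimes N)=2\dim\ker(1+\theta\Lambda_N).$$
\item If $M$ is a finite-dimensional type A module and $J$ is a Jordan block with eigenvalue $\lambda$, then $\dim H(M\boxtimes B(J))\ge\dim H(M\boxtimes B(\lambda))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The complex $U(\theta)\boxtimes N$ is $\widetilde N$ with the extra term $\theta D_1D_2D_3\colon N^0\to N^3$. In the spectral sequence of the filtration, this term affects only the last differential, which becomes $1+\theta\Lambda_N\colon C_{03}\to C_{03}$.

(2) Let $x$ be a variable. Then $M\boxtimes B(x)$ is a finitely generated free complex over a polynomial ring in $x$. It is therefore a direct sum of rank one complexes and two-term complexes. The complex $M\boxtimes B(J)$ is its quotient by a power of $x-\lambda$, and the inequality is clear on each summand.
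\end{proof}

We pass between the two types of modules with the identity bimodule $\DD$ of \cite[Proposition 10.1]{LOT15}. Tensoring with $\DD$ is an equivalence of homotopy categories, and $\CFA\boxtimes\DD\simeq\CFD$. If $M$ has $m_1=0$, then $M\boxtimes\DD$ has
\begin{gather*}
D_1=m_2(\cdot,\rho_3),\qquad D_2=m_2(\cdot,\rho_2),\qquad D_3=m_2(\cdot,\rho_1),\\
D_{12}=m_3(\cdot,\rho_3,\rho_2),\qquad D_{23}=m_3(\cdot,\rho_2,\rho_1),\\
D_{123}=m_2(\cdot,\rho_{123})+m_4(\cdot,\rho_3,\rho_2,\rho_1).
\end{gather*}
In particular, for invertible $\Lambda$,
\begin{equation}\label{eq_UB}
U(1+\Lambda^{-1})\boxtimes\DD\cong B(\Lambda).
\end{equation}

We now turn to topology. A \emph{piece} is a manifold $X$ bounded by tori, of which one, denoted $T$, is parametrized, while each of the others carries two essential sutures. A piece is a bordered sutured manifold in the sense of Zarev \cite{Zarev}. Its diagrams are bordered diagrams with the usual basepoint $z$ and two more basepoints for each sutured torus. The component of the complement of the $\beta$-curves that contains $z$ is planar and contains no other basepoint.

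Weights on the regions define twisted modules $\CFA(X)$ and $\CFD(X)$ over $\bK$. The \emph{weight of the piece} is the weight of the provincial periodic domain that represents $[T]\in H_2(X)$, where $T$ has the boundary orientation.

We use the pairing theorem of \cite{LOT18,Zarev}, whose twisted form is \cite[Theorem 4.9]{AL}. It says that the box tensor product of the modules of two weighted bordered sutured diagrams computes the twisted sutured Floer homology of their union. We always choose admissible diagrams for type A modules unless an explicit model is given, so that these modules are bounded.

For two pieces $X$ and $X'$, the union is $(X\cup X')^\circ$. The sphere $S$ is homologous, up to sign, to the sum of the two boundary tori pushed into $X$ and $X'$. So $\xi(S)=1$ exactly when the two weights have product $1$.

Without weights and sutured tori, the next lemma also follows from the extendability theorem of \cite{HRW}.

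\begin{Lemma}\label{lem_closed}
For any weighted piece $X$, the reduced model $N$ of $\CFD(X)$ is closed.
\end{Lemma}

\begin{proof}
Take the punctured torus with its two $\alpha$-arcs and one circle $\beta_0$ parallel to the boundary. Place $z$ between $\beta_0$ and the boundary, and place a second basepoint on the other side of $\beta_0$. The regions without basepoints are three rectangles along the boundary, so the type A module of this diagram is $U(0)$. By Lemma \ref{lem_pair}(1), the complex $\widetilde N$ computes the twisted sutured Floer homology of the union of this diagram with a diagram for $X$.

In the union, $z$ lies in a planar component of the complement of the $\beta$-curves. This component contains no other basepoint and has $\beta_0$ in its boundary. Sliding $\beta_0$ over the other boundary curves turns it into a small circle around $z$, disjoint from all $\alpha$-curves. We can achieve admissibility by winding away from this circle. The resulting diagram has no generators.
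\end{proof}

Let $P$ be the piece $T^2\times[0,1]$ given by the diagram in the next proof. We write $P_\tau$ when it is given weight $\tau\in\bK^*$. Gluing $P$ to a parametrized torus turns that torus into a sutured one.

\begin{Proposition}\label{prop_cap}
There is a sign $e=\pm1$ with the following property. If $\tau\ne1$ and $\lambda(\tau)=1+\tau^{e}$, then
$$
\CFD(P_\tau)\simeq B(\lambda(\tau))^{\oplus2},\qquad
\CFA(P_{\tau^{-1}})\simeq U(\lambda(\tau)^{-1})^{\oplus2}.
$$
Moreover, $N=\CFD(P_1)$ is reduced, bounded and closed, and $\Lambda_N=0$.
\end{Proposition}

\begin{proof}
{\bf Step 1: the diagram.} Identify opposite sides of $[-1,1]^2$ and remove a small neighborhood of the corners. The sides are the $\alpha$-arcs. Consider the two disks
$$R_\alpha=\{|x|\le0.6,\ |y|\le0.2\},\qquad R_\beta=\{|x|\ge0.4,\ |y|\le0.1\}.$$
The $\alpha$-circle is $\partial R_\alpha$, and the $\beta$-circles are $\partial R_\beta$ and $\{x=0\}$. Put $z$ in the lower left corner region, and put the other two basepoints at $(\pm0.5,0)$. This diagram describes a solid torus with its core removed and with meridional sutures around the core.

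Let $Q_1,Q_2,Q_3$ be the lower right, upper right and upper left corner regions. Let $F_L,F_R$ be the left and right halves of $R_\beta\setminus R_\alpha$, and let $G_L,G_R$ be those of $R_\alpha\setminus R_\beta$. The provincial periodic domains are the multiples of $G_L+G_R-F_L-F_R$. Give $F_L$ the weight $t$ and all other regions the weight $1$. The weight of the piece is then $\tau=t^{\pm1}$, with a fixed sign.

The intersection points are
$$p=(0,1),\quad l_\pm=(-0.6,\pm0.1),\quad r_\pm=(0.6,\pm0.1),\quad s_\pm=(0,\pm0.2),\quad q_\pm=(1,\pm0.1).$$
The space $N_0$ has the four generators $\{p,l_\pm\}$ and $\{p,r_\pm\}$, which we abbreviate to $l_\pm$ and $r_\pm$. The space $N_1$ has the four generators $y_{ij}=\{s_i,q_j\}$ with $i,j\in\{+,-\}$.

{\bf Step 2: the differential.} Suppose a domain has multiplicities $n_1,n_2,n_3$ on $Q_1,Q_2,Q_3$ and $f_L,f_R,g_L,g_R\ge0$ on $F_L,F_R,G_L,G_R$. Put $a=f_L+g_L$ and $b=f_R+g_R$. Its corner numbers are $c(p)=n_1-n_2+n_3$ and
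\begin{align*}
c(l_+)&=n_3-a, & c(s_+)&=n_2-n_3+g_L-g_R,\\
c(l_-)&=a, & c(s_-)&=-n_1-g_L+g_R,\\
c(r_+)&=b-n_2, & c(q_+)&=n_2-n_3+f_L-f_R,\\
c(r_-)&=n_1-b, & c(q_-)&=-n_1-f_L+f_R.
\end{align*}
Orient the surface so that a domain goes from $\mathbf x$ to $\mathbf y$ when $c=\mathbf x-\mathbf y$. Then $Q_i$ carries the label $\rho_i$; the reverse labeling would violate $D_2D_1=0$ in the formulas below. Solving $c=\mathbf x-\mathbf y$ gives the following.

There is no nonzero provincial domain, and there is no domain for $D_{23}$. The domains for $D_1,D_2,D_3$ are
$$Q_1,\ Q_1+F_R,\ Q_1+G_R;\qquad Q_2,\ Q_2+F_R,\ Q_2+G_R;\qquad Q_3,\ Q_3+F_L,\ Q_3+G_L.$$
Each is an embedded polygon with four convex corners and one Reeb chord, so each has exactly one holomorphic representative. Therefore
\begin{align*}
D_1&\colon\quad r_+\mapsto y_{+-}+y_{-+},\quad r_-\mapsto y_{--},\\
D_2&\colon\quad y_{++}\mapsto r_+,\quad y_{+-}\mapsto r_-,\quad y_{-+}\mapsto r_-,\\
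D_3&\colon\quad l_+\mapsto y_{++},\quad l_-\mapsto t\,y_{+-}+y_{-+},
\end{align*}
and these maps vanish on the unlisted generators. The only domain for $D_{12}$ goes from $r_+$ to $r_-$. The domains for $D_{123}$ are $Q_1+Q_2+Q_3$ plus one of $F_R$, $G_R$, $F_L+F_R$, $G_L+G_R$. Hence
$$D_{123}\,l_+=\epsilon_1y_{-+}+\epsilon_2y_{+-},\qquad D_{123}\,l_-=(\epsilon_3t+\epsilon_4)\,y_{--}$$
for some $\epsilon_i\in\bF$ independent of $t$. In particular $N$ is reduced and bounded.

{\bf Step 3: the map $\Lambda_N$.} The maps $D_1,D_2,D_3$ all have rank two, so $C_{02}=C_{13}=0$. The space $C_{03}\subset N^0$ is spanned by $l_\pm$. The quotient $N_1/\im D_3$ has basis $y_{+-},y_{--}$, and in this quotient
\begin{align*}
D_{123}\,l_+&=(\epsilon_1t+\epsilon_2)\,y_{+-}, & D_1D_2D_3\,l_+&=(1+t)\,y_{+-},\\
D_{123}\,l_-&=(\epsilon_3t+\epsilon_4)\,y_{--}, & D_1D_2D_3\,l_-&=(1+t)\,y_{--}.
\end{align*}
Lemma \ref{lem_closed} at $t=1$ forces $\epsilon_1+\epsilon_2=\epsilon_3+\epsilon_4=1$. So $\Lambda_N$ is diagonal with entries $\lambda_j=1+\tau^{e_j}$, for $j=1,2$, where $e_1,e_2$ are fixed signs. This proves the claim about $P_1$.

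For $\tau\ne1$, Lemma \ref{lem_split} and a dimension count give $\CFD(P_\tau)\cong B(\lambda_1)\oplus B(\lambda_2)$. Since $1+(1+\tau^{-e_j})^{-1}=\lambda_j^{-1}$, equation \eqref{eq_UB} gives
$$\CFA(P_{\tau^{-1}})\simeq U(\lambda_1^{-1})\oplus U(\lambda_2^{-1}).$$
By Lemma \ref{lem_pair}(1), the homology of $\CFA(P_{\tau^{-1}})\boxtimes\CFD(P_\tau)$ has dimension $8$ if $\lambda_1=\lambda_2$, and dimension $4$ otherwise. By Propositions \ref{prop_ball} and \ref{prop_omega}(1), this dimension is at least $2\cdot4\,\omega(T^2\times[0,1])\ge8$. Hence $\lambda_1=\lambda_2$ for all $\tau\neq1$, and so $e_1=e_2$.
\end{proof}

\section{Proof of Proposition \ref{prop_product}}\label{sec_product}

We need two lemmas. The first deals with the tori between inner blocks, and the second with the outer blocks.

\begin{Lemma}\label{lem_inner}
Suppose $X$ and $X'$ are bounded by $d\ge2$ and $d'\ge2$ tori respectively. Let $Z$ be obtained by gluing them along one torus $T$. Then $\omega(Z)\ge\omega(X)\,\omega(X')$.
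\end{Lemma}

\begin{proof}
Choose sutures and a generic character $\xi$ that realize $\omega(Z)$. Both sides of $T$ contain boundary components of $Z$, so $[T]$ has infinite order in $H_2(Z)$. Pull $\xi$ back to $Z^\circ$, and realize it by weights on diagrams for the pieces $X$ and $X'$. Then $X'$ has some weight $\tau\ne1$, and $X$ has weight $\tau^{-1}$. Put $M=\CFA(X)$ and $\lambda=\lambda(\tau)$, and let $N$ be the reduced model of $\CFD(X')$. By Proposition \ref{prop_ball},
\begin{equation}\label{eq_Z}
\dim H(M\boxtimes N)=2\cdot2^{d+d'-2}\,\omega(Z).
\end{equation}

Glue $P_{\tau^{-1}}$ to $X'$. Lemma \ref{lem_pair}(1) and Propositions \ref{prop_cap} and \ref{prop_ball} give
$$4\dim\ker(\Lambda_N-\lambda)=\dim H(\CFA(P_{\tau^{-1}})\boxtimes N)\ge2\cdot2^{d'}\omega(X').$$
By Lemma \ref{lem_split}, a direct sum decomposition of $N$ therefore contains at least $2^{d'-1}\omega(X')$ summands $B(J)$, where each $J$ is a Jordan block with eigenvalue $\lambda$.

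Next glue $P_\tau$ to $X$. For each such $J$, Lemma \ref{lem_pair}(2) gives
$$\dim H(M\boxtimes B(J))\ge\dim H(M\boxtimes B(\lambda))=\tfrac12\dim H(M\boxtimes\CFD(P_\tau))\ge2^d\omega(X).$$
Adding these contributions and comparing with \eqref{eq_Z} proves the lemma.
\end{proof}

\begin{Lemma}\label{lem_outer}
Suppose $X$ is irreducible and $\partial X$ is a single incompressible torus. For a suitable parametrization of $\partial X$, the reduced model of $\CFD(X)\otimes\bar\bF$ has a direct summand $N$ with the following property. For every nonzero $\lambda\in\fm$, there is a type D structure $N_\lambda$, free over $\cO$, such that
\begin{enumerate}
\item $N_\lambda\otimes\cO/\fm\cong N$;
\item $N_\lambda\otimes\bK$ has a direct summand $B(J)$, where $J$ is a Jordan block with eigenvalue $\lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The boundary of a periodic domain lies in the kernel of $H_1(\partial X)\to H_1(X)$, which has rank one. Choose the parametrization so that every periodic domain has multiplicity zero along $\rho_1$. The multiplicity along $\rho_1$ then defines a $\bZ$-grading on $\CFD(X)$. The maps $D_1,D_{12},D_{123}$ raise this grading by one, and the other maps preserve it.

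By Lemmas \ref{lem_closed} and \ref{lem_split}, the reduced model over $\bar\bF$ is $B(\Lambda')\oplus N$. Here $\Lambda'$ is invertible, $N$ is closed, and $\Lambda_N$ is nilpotent. All choices in the proof of Lemma \ref{lem_split} can be made homogeneous, so $N$ is graded.

{\bf Step 1: $N_0\ne0$.} Suppose $N_0=0$. Then the only structure map of $N$ is $\Xi=D_{23}$, which is invertible because $N$ is closed. Let $M$ be the type A module on $N_1$ with operations
$$m_{j+2}(v,\rho_2,\underbrace{\rho_{12},\dots,\rho_{12}}_{j-1},\rho_1)=\Xi^jv\qquad(j\ge1).$$
Then $M\boxtimes\DD=N$, and \eqref{eq_UB} gives $\CFA(X)\otimes\bar\bF\simeq U(1+\Lambda'^{-1})\oplus M$.

Pair this module with the bounded structure $\CFD(P_1)$. The first summand is an iterated extension of modules $U(\theta)$ with $\theta$ a scalar. Its pairing is acyclic by Lemma \ref{lem_pair}(1) and Proposition \ref{prop_cap}. The pairing with $M$ is $N_1\otimes\langle y_{++},y_{+-},y_{-+},y_{--}\rangle$ with differential
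$$\Xi\otimes D_1D_2+\Xi^2\otimes D_1D_{12}D_2,$$
where the maps $D_I$ are now those of $P_1$. The map $D_1D_2$ sends $y_{++}$ to $y_{+-}+y_{-+}$ and $y_{+-}$ to $y_{--}$. The map $D_1D_{12}D_2$ can be nonzero only on $y_{++}$, with image in $\langle y_{--}\rangle$. So the rank of the differential is half the dimension, and this pairing is also acyclic. By Proposition \ref{prop_ball}, we conclude that $\SFH(X,\gamma)=0$ for some $\gamma$. This contradicts Proposition \ref{prop_norm}.

{\bf Step 2: the spaces $C_{03},C_{23},C_{12},C_{01}$ of $N$ are nonzero.} Let $j$ be the top degree of $N_0$. Then $N^0$ has no $C_{02}$-part in degree $j$, so
$$\dim (N_0)_j=c_{01}+c_{03}.$$
Here $c_{01},c_{03},c_{13}$ denote the dimensions of the parts of $C_{01},C_{03},C_{13}$ that lie in degree $j+1$ of $N^1$ or $N^3$. Since $N_0$ vanishes in degree $j+1$, there is no $C_{12}$-part or $C_{23}$-part in that degree. Hence
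$$c_{01}+c_{13}=\dim(N_1)_{j+1}=c_{03}+c_{13}.$$
Thus $c_{01}=c_{03}>0$, and the claim follows from \eqref{eq_dims}.

{\bf Step 3: the deformation.} Keep $\widetilde N$ fixed, and let $\varphi_0,\psi_0$ be the identifications that define $N$. Choose bases of the spaces $C_{ij}$, and choose one basis vector $v_{ij}$ in each of the four spaces of Step 2. Let $\varphi_1,\psi_1$ be isomorphisms that take bases to bases, with
$$\varphi_1(v_{12})=v_{01},\quad \varphi_1(v_{23})=v_{03},\quad \psi_1(v_{23})=v_{12},\quad \psi_1(v_{03})=v_{01}.$$
Put $\varphi_u=(1-u)\varphi_0+u\varphi_1$ and $\psi_u=(1-u)\psi_0+u\psi_1$. Let $\Lambda_u$ be the composition \eqref{eq_cycle} for this pair. Then $\Lambda_0$ is nilpotent, while $\Lambda_1v_{03}=v_{03}$.

Multiply $\det(x-\Lambda_u)$ by a power of $\det\varphi_u\det\psi_u$ to get a polynomial in $\bar\bF[u,x]$. Write this polynomial as $x^mg(u,x)$ with $g(u,0)\not\equiv0$. Since $\Lambda_1$ is not nilpotent, $m<\dim C_{03}$. Since $\Lambda_0$ is nilpotent, it follows that $g(0,0)=0$.

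Now let $\lambda\in\fm$ be nonzero. The polynomial $g(u,\lambda)\in\cO[u]$ reduces modulo $\fm$ to the nonzero polynomial $g(u,0)$, which has the root $0$. As $\bK$ is algebraically closed, $g(u,\lambda)$ has a root $u\in\fm$. For this $u$, the maps $\varphi_u,\psi_u$ are invertible over $\cO$ and reduce to $\varphi_0,\psi_0$. They define a type D structure $N_\lambda$ that satisfies (1). Since $\lambda$ is an eigenvalue of $\Lambda_u$, property (2) follows from Lemma \ref{lem_split}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_product}]
The dual graph of the system is a tree, so there are $\ell\ge2$ outer blocks $Y_1,\dots,Y_\ell$. Let $Z$ be the union of the inner blocks. If there are none, let $Z$ be a collar of the unique torus. Every connected union of inner blocks has at least two boundary components. By Lemma \ref{lem_inner} and induction, or by Proposition \ref{prop_omega}(1) if $k=0$,
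$$\omega(Z)\ge\omega(X_1)\cdots\omega(X_k).$$
It remains to show that $\dim\HF(Y)\ge2\,\omega(Z)$.

Parametrize each $\partial Y_i$ as in Lemma \ref{lem_outer}. Join the boundary components of $Z$ by a tree of framed arcs. This gives a bordered sutured manifold with a bounded type A multimodule $M$ over $\bF$, with one action for each torus; see \cite{Zarev,Hanselman}. For type D structures $E_1,\dots,E_\ell$ over a common field, write
$$r(E_1,\dots,E_\ell)=\dim H(M\boxtimes E_1\boxtimes\cdots\boxtimes E_\ell).$$
Since $M$ is bounded, $r$ depends only on the homotopy types of the $E_i$, and the differential is polynomial in their structure constants.

Set $\tau_i=1+s$ for $i<\ell$, and $\tau_\ell=(1+s)^{1-\ell}$. Then $\prod_i\tau_i=1$, and each $\lambda_i=\lambda(\tau_i)$ is a nonzero element of $\fm$. Let $N^{(i)}$ and $N^{(i)}_{\lambda_i}$ be given by Lemma \ref{lem_outer} for $Y_i$. We have
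\begin{align*}
\dim\HF(Y)&=r(\CFD(Y_1),\dots,\CFD(Y_\ell))\\
&\ge r(N^{(1)},\dots,N^{(\ell)})\\
&\ge r(N^{(1)}_{\lambda_1}\otimes\bK,\dots,N^{(\ell)}_{\lambda_\ell}\otimes\bK)\\
&\ge r(B(\lambda_1),\dots,B(\lambda_\ell)).
\end{align*}
The first inequality passes to direct summands. The second holds because the rank of a matrix over $\cO$ cannot increase under reduction modulo $\fm$. The third follows from Lemma \ref{lem_outer}(2) and Lemma \ref{lem_pair}(2), applied to one factor at a time.

By Proposition \ref{prop_cap}, the last term equals
$$2^{-\ell}\,r(\CFD(P_{\tau_1}),\dots,\CFD(P_{\tau_\ell}))=2^{-\ell}\dim\SFH(Z^\circ;\xi)$$
for some sutures on $\partial Z$ and some character $\xi$ with $\xi(S)=(\prod_i\tau_i)^{\pm1}=1$. By Proposition \ref{prop_ball} and \eqref{eq_omega}, this is at least $2^{-\ell}\cdot2\cdot2^\ell\omega(Z)=2\,\omega(Z)$.
\end{proof}

\section{Proof of the main theorem}\label{sec_main}

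We can now combine Propositions \ref{prop_product} and \ref{prop_omega}.

\begin{MainAgain}
Let $Y$ be an irreducible rational homology sphere with a torus system that has $n$ tori and $k$ inner blocks. Then $\dim_\bF\HF(Y)\ge\max\{2^{k+1},2n-2\}$. The dimension is at least $2^n$ if the system is nested, and at least $2^{(n+1)/2}$ if $Y$ is a graph manifold.
\end{MainAgain}

\begin{proof}
Every torus in $Y$ separates, so the dual graph of any torus system is a tree. By Kneser--Haken finiteness, the given system is contained in a maximal one. Suppose the maximal system has $n'$ tori and inner blocks $X_1,\dots,X_{k'}$, where $X_j$ has $d_j$ boundary components. Each original inner block contains a new one, so $k'\ge k$. Counting edges in the tree gives
\begin{equation}\label{eq_tree}
n-1\le n'-1=\sum_{j=1}^{k'}(d_j-1).
\end{equation}

By maximality, every incompressible torus in $X_j$ is boundary-parallel. Also $X_j$ is not $T^2\times[0,1]$. By Thurston's hyperbolization theorem \cite{Thurston} and the classification of atoroidal Seifert manifolds, there are three cases.

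{\bf Case 1.} $X_j$ is hyperbolic. Then $\omega(X_j)\ge d_j+1$ by Proposition \ref{prop_omega}(1).

{\bf Case 2.} $X_j$ is the product of a pair of pants and a circle. Then $d_j=3$ and the Thurston norm is not identically zero, so $\omega(X_j)\ge2$.

{\bf Case 3.} $X_j$ is a cable space. Then $d_j=2$, and $X_j$ is the exterior of a torus knot together with an axis that it links $l\ge2$ times. So $\omega(X_j)\ge2$ by Proposition \ref{prop_omega}(2).

In every case $\omega(X_j)\ge\max\{2,d_j-1\}$. Proposition \ref{prop_product} now gives
$$\dim\HF(Y)\ge2^{k'+1}\ge2^{k+1}.$$
A product of numbers that are at least $2$ is at least their sum, so \eqref{eq_tree} also gives $\dim\HF(Y)\ge2(n-1)$.

For a nested system we have $k=n-1$. For a graph manifold Case 1 does not occur, so $d_j\le3$ for all $j$, and \eqref{eq_tree} gives $k'\ge(n-1)/2$. This proves the last two claims.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_Kh}]
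The double branched cover $\Sigma(L)$ is an irreducible rational homology sphere. The Conway spheres lift to tori, which are incompressible by the equivariant loop theorem \cite{MY}. If two of the tori were parallel, the covering involution would preserve a product structure between them \cite{MS}, and the corresponding spheres would be parallel. So the tori form a torus system, which is nested if the spheres are. By \cite{OS05}, we have $\dim\Khr(L;\bF)\ge\dim\HF(\Sigma(L))$. Now apply Theorem \ref{thm_main}.
\end{proof}

\begin{remark}
The constants in Theorem \ref{thm_main} are not optimal for small $n$. For $n=1$, the argument gives another proof that a toroidal irreducible integer homology sphere is not an L-space, but it does not recover the bound $5$ of \cite{HRW}. We have not treated non-separating tori. For systems that are not nested, the bound fails to be exponential in $n$ only because of Case 1. It would become exponential if $\omega(X)$ grew exponentially with the number of cusps of a hyperbolic manifold $X$, and we do not know whether this is so.
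\end{remark}

\end{document}
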